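# The KPZ equation as the weak-noise limit of planar reaction–diffusion fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a stable travelling front of a reaction–diffusion system on $\mathbb R^2$, perturbed by translation-invariant noise of strength $\varepsilon$. We prove that on lengths $\varepsilon^{-2}$ and times $\varepsilon^{-4}$ the position of the front converges to the Cole–Hopf solution of the KPZ equation on the whole line. The convergence holds under a coupling, with a polynomial rate. For a standing front, as in the stochastic Allen–Cahn equation, the limit is the Edwards–Wilkinson equation.

## 1. Introduction

### 1.1 The result

Write $w=(x,y)$ and $z=(x',y')$ for points of $\mathbb R^2$. We study the Itô equation
$$du=(\Delta u+f(u))\,dt+\varepsilon g(u)\,dW,\qquad dW(t,w)=\int\rho(w-z)\,\xi(dt,dz),\tag{1.1}$$
where $u\in\mathbb R^d$ and $\xi$ is space-time white noise. Let $(\cdot,\cdot)$ be the $L^2$ pairing in $x$. We assume the following.

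**(H1)** The maps $f,g:\mathbb R^d\to\mathbb R^d$ are smooth. Either both are globally Lipschitz, or $d=1$, $g\equiv1$ and $f$ is a polynomial of odd degree with negative leading coefficient. Solutions are mild solutions of at most polynomial growth in space.

**(H2)** There is a bounded solution of $\Phi''+c\Phi'+f(\Phi)=0$ with a spectral gap. That is, for $L=\partial_x^2+c\partial_x+f'(\Phi)$ there is $\psi$ with $L^*\psi=0$ and $(\psi,\Phi')=1$. The functions $\psi,\Phi'$ decay exponentially with all their derivatives. For some $\mu>0$ and all bounded uniformly continuous $\varphi$ with $(\psi,\varphi)=0$,
$$\|e^{tL}\varphi\|_\infty\le Ce^{-\mu t}\|\varphi\|_\infty .$$

**(H3)** The kernel $\rho\in C_c^\infty(\mathbb R^2)$ is even in $y$, and $\sigma:=\|\alpha\|_{L^2(\mathbb R)}>0$, where
$$\alpha(x')=-\iint\psi(x)\cdot g(\Phi(x))\,\rho(x-x',y)\,dx\,dy .$$

Hypothesis (H2) holds for every scalar bistable $f$ with nondegenerate stable zeros, with $\psi$ proportional to $e^{cx}\Phi'$ [FM, He]. In particular, the Allen–Cahn and Nagumo equations with additive noise are covered.

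Put $\lambda=c/2$ and $e_\lambda(h)=(e^{\lambda h}-1)/\lambda$, with $e_0(h)=h$. Given a space-time white noise $\Xi$ on $\mathbb R_+\times\mathbb R$, the Cole–Hopf solution of
$$\partial_t\mathcal H=\partial_y^2\mathcal H+\tfrac c2(\partial_y\mathcal H)^2+\sigma\Xi,\qquad \mathcal H(0)=\mathcal H_0,\tag{1.2}$$
is defined by requiring that $\mathcal Y=e_\lambda(\mathcal H)$ solve $\partial_t\mathcal Y=\partial_y^2\mathcal Y+\sigma(1+\lambda\mathcal Y)\Xi$.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\varepsilon^N)$ for every $N$.

**Theorem 1.** *Assume (H1)–(H3). There are $\kappa>0$ and constants $c_2,c_4$, depending only on $f,g,\Phi,\rho$, with the following property. Set $c_\varepsilon=c+c_2\varepsilon^2+c_4\varepsilon^4$. Fix $T>0$, $M\ge5$ and $\mathcal H_0\in C_b^\infty(\mathbb R)$, and let $u$ solve (1.1) with*
$$u(0,x,y)=\Phi(x-\mathcal H_0(\varepsilon^2y)).$$
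*Then there is a space-time white noise $\Xi^\varepsilon$ on the same probability space such that the corresponding solution $\mathcal H^\varepsilon$ of (1.2) satisfies, w.o.p.,*
$$\sup_{t\le T\varepsilon^{-4}}\ \sup_{|x|,|y|\le\varepsilon^{-M}}\Big|u(t,x,y)-\Phi\big(x-c_\varepsilon t-\mathcal H^\varepsilon(\varepsilon^4t,\varepsilon^2y)\big)\Big|\le\varepsilon^\kappa .$$

The law of $\mathcal H^\varepsilon$ does not depend on $\varepsilon$, so results on the KPZ equation transfer to the front. Here is one example.

**Corollary 2.** *Suppose also that $d=1$, $\Phi$ is strictly monotone, $c\neq0$ and $\mathcal H_0=0$. Let $X_\varepsilon$ be the largest $x\in[-\varepsilon^{-5},\varepsilon^{-5}]$ with $u(T\varepsilon^{-4},x,0)=\Phi(0)$, and let $\mathsf t=c^4\sigma^4T/32$. As $\varepsilon\to0$ and then $T\to\infty$,*
$$\mathsf t^{-1/3}\big(c\,(X_\varepsilon-c_\varepsilon T\varepsilon^{-4})+\mathsf t/12\big)$$
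*converges in law to the GOE Tracy–Widom distribution.*

*Proof.* By Theorem 1, $X_\varepsilon$ exists w.o.p. and $X_\varepsilon-c_\varepsilon T\varepsilon^{-4}$ converges in law to $\mathcal H(T,0)$. By scaling, $\lambda\mathcal H(T,0)$ has the law of $\log\mathcal Z(\mathsf t,0)$, where $\partial_t\mathcal Z=\frac12\mathcal Z''+\mathcal Z\Xi$ and $\mathcal Z(0)=1$. By [V, MQR], $2\mathsf t^{-1/3}(\log\mathcal Z(\mathsf t,0)+\mathsf t/24)$ converges to the GOE law. ∎

Theorem 1 is a weak universality statement. We make no claim about $t\to\infty$ at fixed $\varepsilon$.

### 1.2 Previous results

The description of noisy fronts by stochastic interface equations goes back to Kawasaki–Ohta [KO] and Kardar–Parisi–Zhang [KPZ]. A formal reduction of equations like (1.1) to the KPZ equation is given in [RRC]. The closest rigorous results are these.

- **One dimension.** The front is a point that moves diffusively. See [F1, BDP], and [XZZ, EFHP] for recent work.
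- **Stability of planar fronts.** Van den Bosch and Hupkes prove stability for exponentially long times on cylinders of fixed width [BH1]. On $\mathbb R^2$, with noise localised in $y$, they reach times of almost $\varepsilon^{-4/3}$ [BH2].
- **Sharp-interface limits.** Xu and Zhou [XZ] obtain a stochastic curvature flow for short times. Their noise is smooth on the macroscopic spatial scale.
- **Linear fluctuations.** Gaussian fluctuations of a flat immobile interface are proved for a linearised SPDE in [F2], and for Glauber–Kawasaki dynamics in [FLS].
- **No noise.** De Rijk and van Winden [RW] justify (1.2) with $\sigma=0$ for small bounded perturbations of fronts in general systems.
- **Weak KPZ universality.** This is known for many models whose state is already a height function or its gradient, for example [BG, DT, HQ, AC, Y].

To my knowledge, Theorem 1 is the first rigorous derivation of the KPZ equation from a reaction–diffusion equation in two dimensions. It also gives stability of the modulated front up to times of order $\varepsilon^{-4}$, for noise that is not localised.

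### 1.3 Method

We start from the scheme used by Schindler and Blömker [SB] for a Cahn–Hilliard droplet. One takes Fermi coordinates around a slow manifold and derives the exact Itô equation for the position. The transverse part is then controlled by the spectral gap, stopping times and high moments.

Here the position is a function $h(t,y)$, as in [Ka, RW], and its slope has no spectral gap. After a Cole–Hopf transform, as in [BG, DT], the equation for the position has an error of size $\varepsilon^2$ that acts for a time $\varepsilon^{-4}$. We remove it with correctors, in the spirit of [PSV].

- At order $\varepsilon^2$, every nonconstant term contains the transverse part, so the spectral gap applies.
- At order $\varepsilon^3$, a cubic term in the slope survives. Reflection symmetry and the $\frac12$-Hölder regularity of $h$ make it decay like $s^{-5/4}$ under the heat flow. This rate is integrable.
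- At order $\varepsilon^4$, a law of large numbers suffices.

The use of a lower bound on the linear equation to control slopes follows [AC].

## 2. Preliminaries

Let $T_\varepsilon=T\varepsilon^{-4}$, $\ell=\varepsilon^{-M-1}$ and $\langle\cdot\rangle=1+|\cdot|$. Let $P_t=e^{t\partial_y^2}$, with kernel $\Gamma_t$. The rate $\mu>0$ may decrease from line to line. We write $\|\cdot\|_q$ for the $L^q(\Omega)$ norm and BDG for the Burkholder–Davis–Gundy inequality.

**Lemma 2.1.** *Let $X$ be a continuous random field on a box of side at most $\varepsilon^{-C}$. Suppose that, for some $\vartheta>0$ and all $q$,*
$$\|X(w)\|_q\le C_q\mathfrak a,\qquad\|X(w)-X(w')\|_q\le C_q\varepsilon^{-C}\mathfrak a|w-w'|^\vartheta.$$
*Then $\|\sup|X|\|_q\le C_{q,\iota}\varepsilon^{-\iota}\mathfrak a$ for all $q$ and all $\iota>0$.*

*Proof.* Interpolating the two bounds gives increments at most $C_q\varepsilon^{-\iota/2}\mathfrak a|w-w'|^{\vartheta'}$ for some $\vartheta'>0$. Apply Kolmogorov's criterion on unit cubes and sum the $q$-th powers, with $q$ large. ∎

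We apply this lemma to stochastic convolutions whose integrands have polynomially bounded moments. The crude increment bound then follows from BDG and the Hölder continuity of the kernel, so we only check the pointwise bound.

Define
$$|\varphi|_{k,N}=\max_{|j|\le k}\sup_w\langle w\rangle^{-N}|\partial^j\varphi(w)|.$$
Let $E$ be the space of smooth pairs $\eta=(p(y),v(x,y))\in\mathbb R\times\mathbb R^d$ such that every derivative grows at most polynomially and $(\psi,v(\cdot,y))=0$ for all $y$. On $E$ set
$$\mathcal A\eta=(p_{yy},Lv+v_{yy}),\qquad S_t\eta=(P_tp,\ P_te^{tL}v).$$

**Lemma 2.2.** *For $\eta\in E$ and all $k,N$,*
$$|P_tp|_{k,N}\le C\langle t\rangle^{N/2}|p|_{k,N},\qquad|P_te^{tL}v|_{k,N}\le Ce^{-\mu t}|v|_{k,N}.$$

*Proof.* The first bound is immediate. Let $Q\varphi=\varphi-(\psi,\varphi)\Phi'$ and let $\mathsf k_t$ be the kernel of $e^{tL}Q$. By (H2), $\int|\mathsf k_t(x,x')|dx'\le Ce^{-\mu t}$.

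Duhamel's formula gives $|\mathsf k_t(x,x')|\le e^{C_0t}\Gamma_t(x+ct-x')+C|\psi(x')|$. Hence, for every $N'$,
$$\int|\mathsf k_t(x,x')|\langle x'\rangle^{N'}dx'\le C_{N'}e^{(C_0+1)t}\langle x\rangle^{N'}.$$
Hölder's inequality with $N'\gg N$ gives exponential decay with weight $N$. Derivatives in $x$ follow from parabolic smoothing for $t\ge1$, and from propagation of regularity for $t\le1$. Finally, $P_t$ costs only a polynomial factor in $t$. ∎

By testing against unit vectors, these bounds also hold for Hilbert-space-valued functions.

**Truncation.** Restrict $\xi$ to $|y'|<\ell/2$ and view it as a white noise on the cylinder $\mathbb R\times(\mathbb R/\ell\mathbb Z)$. Let $u^\ell$ solve (1.1) on the cylinder, with noise $1_{|x'|\le\ell}\,\xi$ and initial value $\Phi(x-h_0(y))$. Here
$$h_0(y)=\chi(y/\ell)\mathcal H_0(\varepsilon^2y),$$
where $\chi\in C_c^\infty(-\frac12,\frac12)$ equals $1$ on $[-\frac14,\frac14]$. We identify functions on the cylinder with periodic functions.

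By the standard Sobolev theory and Moser's estimates, $u^\ell-\Phi(x-ct)$ is a continuous semimartingale in every $H^k$, for as long as $u^\ell$ stays bounded.

In the original variables, the equation for $\mathcal Y$ reads
$$\partial_tY^*=Y^*_{yy}+\varepsilon\sigma(1+\lambda Y^*)\xi^*,\tag{2.1}$$
where $\xi^*$ is a white noise in $(t,y)$.

**Lemma 2.3.** *(a) W.o.p., $|u-u^\ell|\le\varepsilon$ for $t\le T_\varepsilon$ and $|w|\le\ell/8$.*

*(b) Take a solution of (2.1) on $\mathbb R$ and one on $\mathbb R/\ell\mathbb Z$, with uniformly bounded initial data. Suppose that their data and noises agree on $|y-y_0|\le\ell/4$. Then w.o.p., uniformly in $y_0$, they differ by at most $\varepsilon$ for $t\le T_\varepsilon$ and $|y-y_0|\le\ell/8$.*

*Proof.* (a) Let $e(t)=\sup_we^{-|w|}\|(u-u^\ell)(t,w)\|_q$. The data and noises agree on $|w|\le\ell/4$, and $e^{t\Delta}e^{|\cdot|}\le Ce^{Ct}e^{|\cdot|}$. In the Lipschitz case both solutions have moments at most $C_qe^{C_qt}$. BDG and Gronwall's lemma, applied on successive unit time intervals, give
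$$e(t)\le C_qe^{C_qt-\ell/4}.$$

In the polynomial case let $X,X^\ell$ be the Gaussian stochastic convolutions. Then
$$(\partial_t-\Delta)(u-X)=V(u-X)+f(X),\qquad V\le\sup f'.$$
The maximum principle gives the same moment bound. The difference $D=(u-X)-(u^\ell-X^\ell)$ solves $(\partial_t-\Delta)D=\tilde V(D+X-X^\ell)$, where $\tilde V\le\sup f'$ is a polynomial in $u,u^\ell$. Since $\|(X-X^\ell)(t,w)\|_q\le C_qe^{Ct+|w|-\ell/4}$, the maximum principle gives the same bound on $e(t)$.

As $T_\varepsilon=o(\ell)$, the moments of $u-u^\ell$ are $O(e^{-\ell/10})$ in the stated region. Hölder increments have moments at most $C_qe^{C_qT_\varepsilon}$. Interpolate as in Lemma 2.1.

(b) Use the same weight, centred at $y_0$, in the variables $(\varepsilon^4t,\varepsilon^2y)$. Both solutions have bounded moments. BDG gives, for $t\le T$,
$$e(t)^2\le Ce^{-\varepsilon^2\ell/2}+C\int_0^t(t-r)^{-1/2}e(r)^2dr.$$
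Conclude in the same way. ∎

**Lemma 2.4.** *Let $Y^*$ solve (2.1) on $\mathbb R/\ell\mathbb Z$ with $Y^*(0)=e_\lambda(h_0)$. There is a deterministic $\Lambda=o(\log\frac1\varepsilon)$ such that w.o.p. $Y^*=e_\lambda(h^*)$ with $|h^*|\le\Lambda$ for all $t\le T_\varepsilon$ and all $y$.*

*Proof.* For (1.2) with bounded initial data,
$$\mathbb E\sup_{[0,T]\times[y_0,y_0+1]}e^{q|\mathcal H|}\le C(q,T,\|\mathcal H_0\|_\infty)\quad\text{for all }q.\tag{2.2}$$
For $\lambda=0$ this is a Gaussian bound. For $\lambda\neq0$, the comparison principle [CK, Theorem 1.1] reduces it to $\mathcal Z=e^{\lambda\mathcal H}$ with $\mathcal Z(0)=1$. The positive moments of $\sup\mathcal Z$ are finite by Kolmogorov's criterion. By [CK, Theorem 1.4(2)], for small $\mathfrak a$,
$$\mathbb P\Big(\inf_{[0,T]\times[0,1]}\mathcal Z<\mathfrak a\Big)\le C\exp\big(-C^{-1}(|\log\mathfrak a|\log|\log\mathfrak a|)^{3/2}\big),$$
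which gives the negative moments.

Cover the circle by polynomially many intervals of length $\varepsilon^{-2}$. On each, compare $Y^*$ with a solution on the line by Lemma 2.3(b), and apply (2.2). For every fixed $\iota>0$ this gives $|h^*|\le\iota\log\frac1\varepsilon$ w.o.p. A diagonal choice $\iota=\iota(\varepsilon)\to0$ finishes the proof. ∎

From now on $u$ denotes $u^\ell$, until the last step of the proof.

## 3. Fermi coordinates

### 3.1 The stopping time

Let $\gamma(t,y)$ be the continuous solution of $(\psi,u(t,\cdot+\gamma,y)-\Phi)=0$ with $\gamma(0)=h_0$. Set
$$U(t,x,y)=u(t,x+\gamma(t,y),y)=\Phi(x)+\varepsilon v,\qquad\gamma_y=\varepsilon p,\qquad\eta=(p,v),$$
$$h=\gamma-c_\varepsilon t,\qquad Y=e_\lambda(h),\qquad Z=e^{\lambda h}=1+\lambda Y.$$
The constants $c_2,c_4$ are defined in (4.3) and (5.4). Put
$$[\varphi]=\sup_{y\ne\bar y}\frac{|\varphi(y)-\varphi(\bar y)|}{\min(|y-\bar y|,|y-\bar y|^{1/2})}.$$

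Let $k_0$ be an absolute constant larger than the number of derivatives used in Sections 4–6. Let $\delta>0$ be small, and fix an integer $k_1\ge1+k_0/\delta$. The constants $\delta$ and $C_*$ are chosen in Section 6.

Let $\tau$ be the minimum of $T_\varepsilon$ and the first time at which one of the following holds:
$$\text{(i) }\|u\|_{C^{k_1}}=C_*,\qquad\text{(ii) }\|v\|_\infty=\varepsilon^{-\delta},\qquad\text{(iii) }[h]=\varepsilon^{1-\delta},\qquad\text{(iv) }\|h\|_\infty=\Lambda+1.$$
Up to $\tau$ we have $(\psi,U_x)=1-\varepsilon(\psi',v)\ge\frac12$. By the implicit function theorem, $\gamma$ is well defined and is locally a smooth function of $u$. In particular it is a semimartingale.

All pathwise estimates below are for $t\le\tau$, and stochastic integrands are set to zero after $\tau$. We write
$$A\lesssim B\quad\text{if}\quad A\le C\varepsilon^{-C'\delta}B,$$
where $C$ is deterministic and independent of $\varepsilon$, and **$C'$ is an absolute constant**.

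By (iv), $Z^{\pm1}\le\varepsilon^{-o(1)}$. By (i) and implicit differentiation, $\|\varepsilon\eta\|_{C^{k_1-1}}\le C$. Interpolating this with (ii) and (iii) gives the first bound below. The second follows from the first for $s\le1$, and from (iii) for $s\ge1$:
$$\|\eta\|_{C^{k_0}}\le C\varepsilon^{-2\delta},\qquad\|\partial_y^jP_sp\|_{C^{k_0-1}}\lesssim\langle s\rangle^{-1/4-j/2}\quad(j=0,1).\tag{3.1}$$

### 3.2 Exact equations

Define a sheared noise by
$$\int\varphi\,\tilde\xi=\int\varphi\big(t,x'-\gamma(t\wedge\tau,y'),y'\big)\,\xi(dt,dz).$$
The shear is a predictable isometry of $L^2$. By Lévy's theorem, $\tilde\xi$ is a white noise on the cylinder. Set
$$\begin{aligned}
n_z(w)&=g(U(w))\,\rho\Big(x-x'+\varepsilon\int_{y'}^yp,\ y-y'\Big),\qquad m_z(y)=-\frac{(\psi,n_z)}{(\psi,U_x)},\\
a&=\frac{f(U)-f(\Phi)-\varepsilon f'(\Phi)v}{\varepsilon^2}-2pv_{xy}+p^2U_{xx}+\int\big(\tfrac12m_z^2U_{xx}+m_z\partial_xn_z\big)dz,\\
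b&=-\frac{(\psi,a)}{(\psi,U_x)}.
\end{aligned}\tag{3.2}$$
On the cylinder, $n_z$ is also multiplied by $1_{|x'+\gamma(y')|\le\ell}$ and summed over the periodic images of $z$. We call (3.2) without these two modifications the *planar formulas*.

We claim that
$$d\gamma=(c+\gamma_{yy}+\varepsilon^2b)\,dt+\varepsilon\int m_z\,\tilde\xi(dt,dz),\tag{3.3}$$
$$d\eta=(\mathcal A\eta+\varepsilon\mathcal N)\,dt+\int\Sigma_z\,\tilde\xi(dt,dz),\tag{3.4}$$
where
$$\mathcal N=(b_y,\ a+bU_x),\qquad\Sigma_z=(\partial_ym_z,\ n_z+m_zU_x).$$

To see this, write (3.3) with unknown $b$ and $m_z$. We have
$$u_{yy}(x+\gamma,y)=U_{yy}-2\gamma_yU_{xy}-\gamma_{yy}U_x+\gamma_y^2U_{xx}.$$
The Itô–Wentzell formula for $U$ then gives the $v$-component of (3.4); the two terms $\gamma_{yy}U_x$ cancel. The constraint $d(\psi,v)=0$ forces the stated values of $m_z$ and $b$. Differentiating (3.3) in $y$ gives the $p$-component.

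Itô's formula now gives
$$dY=\big(Y_{yy}+\varepsilon^2Z\,(F-c_2-\varepsilon^2c_4)\big)dt+\varepsilon Z\int m_z\,\tilde\xi(dt,dz),\tag{3.5}$$
$$F=b-\lambda p^2+\frac\lambda2\int m_z^2\,dz.$$
It also gives $dZ=\varepsilon Z\big(\beta\,dt+\lambda\int m_z\tilde\xi(dt,dz)\big)$, where
$$\beta=\lambda p_y+\varepsilon\lambda(F+\lambda p^2-c_2-\varepsilon^2c_4).$$

Since $\rho$ has compact support and $\psi$ decays exponentially, there is a fixed $r_0$ with
$$|n_z(w)|\le C1_{|w-z|\le r_0},\qquad|m_z(y)|\le Ce^{-\mu|x'|}1_{|y-y'|\le r_0}.\tag{3.6}$$
The same bounds hold for spatial derivatives. For the planar formulas they also hold, with $\lesssim$, for the first three derivatives in the parameter $\varepsilon$ at fixed $\eta$, uniformly over parameter values in $[0,\varepsilon]$.

## 4. Local polynomials

A symmetric $j$-linear form $B$ on $E$ is *local of order $k$* if, for **every** $N$, there is a finite best constant $\|B\|_N$ such that
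$$|B(\eta_1,\dots,\eta_j)|\le\|B\|_N\prod_i|\eta_i|_{k,N}.$$
A *local polynomial* is a finite sum $G(\eta)=\sum_jB_j(\eta,\dots,\eta)$. Put $\|G\|_N=\sum_j\|B_j\|_N$ and $\|G\|=\|G\|_4$.

Let $\theta_y$ denote translation by $y$. We also write $G$ for the field $(t,y)\mapsto G(\theta_y\eta(t))$. Conversely, fields such as $F$ and $p$ are viewed as functionals of $\eta$ by evaluation at $y=0$. The degrees and orders of all local polynomials used below are bounded by absolute constants.

Call $G$ *reflection invariant* if $G\circ\mathcal R=G$, where $\mathcal R\eta=(-p(-y),v(x,-y))$.

By Itô's formula,
$$d(ZG)=Z\,\mathcal LG\,dt+Z\int\big(DG[\theta_y\Sigma_z]+\varepsilon\lambda m_zG\big)\tilde\xi(dt,dz),\tag{4.1}$$
where, at $y=0$,
$$\mathcal LG=DG[\mathcal A\eta+\varepsilon\mathcal N]+\frac12\int D^2G[\Sigma_z,\Sigma_z]\,dz+\varepsilon\beta G+\varepsilon\lambda\int m_z(0)\,DG[\Sigma_z]\,dz.\tag{4.2}$$

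Using the planar formulas, expand $F$ and $\mathcal L$ as formal power series in $\varepsilon$, with coefficients $F_j$ and $\mathcal L_j$. A superscript $0$ denotes the value at $\varepsilon=0$. Thus $m_z^0$ and $\Sigma_z^0$ are deterministic, and
$$\mathcal L_0G=DG[\mathcal A\eta]+\frac12\int D^2G[\Sigma_z^0,\Sigma_z^0]\,dz$$
is an Ornstein–Uhlenbeck generator. Note that $\mathcal L_0$ and $\mathcal L_1$ involve neither $c_2$ nor $c_4$, and that $\mathcal L_2$ does not involve $c_4$.

**Lemma 4.1.** *Let $j\le2$ and let $G$ be a local polynomial.*

*(a) $F_j$ is a reflection invariant local polynomial of degree at most $j+2$. It has parity $(-1)^j$ under $\eta\mapsto-\eta$.*

*(b) $\mathcal L_jG$ is a local polynomial, and $\|\mathcal L_jG\|\le C\|G\|_N$ for some $N$ depending only on the degree of $G$. The operator $\mathcal L_j$ raises the degree by at most $j$, multiplies the parity by $(-1)^j$, and preserves reflection invariance.*

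*(c) Along the solution,*
$$\Big|F-\sum_{i\le j}\varepsilon^iF_i\Big|\lesssim\varepsilon^{j+1},\qquad\Big|\mathcal LG-\sum_{i\le j}\varepsilon^i\mathcal L_iG\Big|\lesssim\varepsilon^{j+1}\|G\|.$$

*Proof.* Each coefficient of (3.2) is built by products, pairings with $\psi$ and integration in $z$ from four kinds of factor:

- derivatives of $p$ and $v$;
- integrals $\int_{y'}^yp$ with $|y-y'|\le r_0$;
- smooth functions of $x$ with bounded derivatives;
- derivatives of $\rho(w-z)$.

Hence each coefficient of $\mathcal N$, $\beta$, $m_z$ and $\Sigma_z$ is a sum of multilinear maps. For every $k,N$, these maps are bounded from $|\cdot|_{k+3,N}$ to $|\cdot|_{k,N'}$ for some $N'$. For $m_z$ and $\Sigma_z$, enlarging $N'$ gains a factor $\langle z\rangle^{-4}$, by the support of $\rho$ and the decay of $\psi$. Substituting such maps into a local form gives a local form. This proves locality and the norm bound.

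The coefficient of $\varepsilon^i$ has degree $i$ in $m_z$ and $\Sigma_z$. It has degree at most $i+1$ in $\beta$, and at most $i+2$ in $\mathcal N$ and $F$. This gives the degrees.

The substitution $(\varepsilon,\eta)\mapsto(-\varepsilon,-\eta)$ leaves $U,n_z,m_z,a,b$ and $\varepsilon\beta$ unchanged. This gives the parities.

Since $\rho$ is even in $y$,
$$n_{(x',y')}[\mathcal R\eta](x,y)=n_{(x',-y')}[\eta](x,-y).$$
So all the planar formulas commute with the reflection.

For (c), the bounds (3.6) give $|\Sigma_z|_{k,4}\lesssim\langle z\rangle^{-4}$, and the same for the $\varepsilon$-derivatives of $\Sigma_z$. By (3.1), the $\varepsilon$-derivatives of $\mathcal N,\beta,F$ are $\lesssim1$ in $C^k$. Taylor's theorem therefore proves (c) for the planar formulas. Since $|\gamma|\le C\varepsilon^{-4}=o(\ell)$, the two cylinder modifications involve only points $z$ at distance at least $\ell/3$ from $(0,y)$. By (3.6) they change $F$ by $\lesssim\ell^{-1}$ and $\mathcal LG$ by $\lesssim\ell^{-1}\|G\|$. Finally, $\ell^{-1}\le\varepsilon^6$. ∎

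**Lemma 4.2 (elimination of $v$).** *For every local polynomial $H$ there is a local polynomial $G$ such that $H+\mathcal L_0G$ depends only on $p$. Both $G$ and $H+\mathcal L_0G$ have degree at most $\deg H$, and they inherit any parity or reflection invariance of $H$. In degree $\deg H$, the polynomials $H+\mathcal L_0G$ and $H(p,0)$ agree.*

*Proof.* Let $B$ be the top homogeneous part of $H$, and put $B'(\eta)=B(\eta)-B(p,0)$. Every term of $B'$ has at least one argument $(0,v)$. By Lemma 2.2,
$$G'(\eta)=\int_0^\infty B'(S_s\eta)\,ds$$
is a local polynomial, and $DG'[\mathcal A\eta]=-B'(\eta)$. The second-order part of $\mathcal L_0$ lowers the degree by two. So the top part of $H+\mathcal L_0G'$ is $B(p,0)$. Repeat for the lower degrees. Each step respects parity and reflection. ∎

**Lemma 4.3.** *Let $J$ be a linear and $K$ a trilinear local form in $p$, both reflection invariant and of order $k$.*

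*(a) The form $\tilde J(\varphi)=J(\int_0^\cdot\varphi)$ is local, with $\|\tilde J\|_N\le C\|J\|_{N+1}$, and*
$$J(\theta_y\varphi)=\partial_y\tilde J(\theta_y\varphi).$$

*(b) We have*
$$|K(\varphi_1,\varphi_2,\varphi_3)|\le C\sum_i|\varphi_i'|_{k,2}\prod_{j\ne i}|\varphi_j|_{k,2}.$$

*Proof.* The reflection sends the constant slope $1$ to $-1$. Hence $J(1)=0$ and $K(1,1,1)=0$. Now write each argument as $\varphi(0)+\int_0^\cdot\varphi'$ and expand. ∎

We apply these lemmas to $F$. Pairing the identity $L(x\Phi')=2\Phi''+c\Phi'$ with $\psi$ gives $(\psi,\Phi'')=-\lambda$, as in [RW]. So the terms in $p^2$ cancel in $F_0$:
$$F_0=-\tfrac12(\psi,f''(\Phi)[v,v])+2p\,(\psi,v_{xy})+\text{const}.$$
By Lemma 4.2 there is an even, reflection invariant $G_0$ of degree at most $2$ such that
$$F_0+\mathcal L_0G_0=:c_2\tag{4.3}$$
is constant.

Next, $F_1+\mathcal L_1G_0$ is odd, reflection invariant and of degree at most $3$. So there is $G_1$ with
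$$F_1+\mathcal L_1G_0+\mathcal L_0G_1=K(p,p,p)+J(p),$$
where $K$ and $J$ are as in Lemma 4.3. Set $H_2=F_2+\mathcal L_2G_0+\mathcal L_1G_1$. Lemma 4.1(c) gives
$$F-c_2=-\mathcal L(G_0+\varepsilon G_1)+\varepsilon\big(K(p,p,p)+J(p)\big)+\varepsilon^2H_2+\mathrm{Rem},\qquad|\mathrm{Rem}|\lesssim\varepsilon^3.\tag{4.4}$$

## 5. The drift error is small

Define
$$\|\varphi\|_*=\|\varphi\|_\infty+\varepsilon^{-1}[\varphi],\qquad[\![A]\!]=\Big\|\sup_{t\le\tau}\Big\|\int_0^tP_{t-r}(ZA)(r)\,dr\Big\|_*\Big\|_q.$$
The bounds on the seminorm $[\![\cdot]\!]$ below hold for every $q$. Only the constant $C$ in $\lesssim$ depends on $q$.

We will use
$$[\varphi]\le\|\varphi'\|_\infty+(2\|\varphi\|_\infty\|\varphi'\|_\infty)^{1/2}.\tag{5.1}$$
We will also use the following heat kernel bounds, which hold on the circle because $\ell^2\ge T_\varepsilon$:
$$\int_0^{T_\varepsilon}\|\Gamma_r\|_{L^2}^2dr\le C\varepsilon^{-2},\qquad\int_0^\infty\|\Gamma_r(\cdot+y)-\Gamma_r\|_{L^2}^2dr\le C|y|,\qquad\int_1^\infty\|\Gamma_r'\|_{L^2}^2dr\le C.\tag{5.2}$$

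Say that a predictable kernel $A_z(t,y)$ has *size* $\mathfrak a$ if, for $j\le3$,
$$\sup_y\int|\partial_y^jA_z|\,dz+\sup_z\int|\partial_y^jA_z|\,dy\le\mathfrak a.$$

**Lemma 5.1.** *If $A$ has deterministic size $\mathfrak a$, then $\mathcal M(t)=\int_0^t\int P_{t-r}A_z(r)\,\tilde\xi(dr,dz)$ satisfies*
$$\Big\|\sup_{t\le T_\varepsilon}\|\mathcal M(t)\|_*\Big\|_q\le C_q\varepsilon^{-1-\delta/4}\mathfrak a.$$

*Proof.* By Schur's test, $\partial_y^jA$ maps $L^2(dy)$ to $L^2(dz)$ with norm at most $\mathfrak a$. BDG and (5.2) give
$$\|\mathcal M(t,y)\|_q\le C\mathfrak a/\varepsilon,\qquad\|\mathcal M(t,y)-\mathcal M(t,\bar y)\|_q\le C\mathfrak a|y-\bar y|^{1/2},\qquad\|\mathcal M_y(t,y)\|_q\le C\mathfrak a.$$
In the last bound we put the derivative on $A$ when $t-r\le1$. Apply Lemma 2.1 to $\mathcal M$, to $\mathcal M_y$, and to the Hölder quotient for $1\le|y-\bar y|\le\ell$. ∎

**Lemma 5.2.** *(a) If $|A|\lesssim\mathfrak a$, then $[\![A]\!]\lesssim\varepsilon^{-4}\mathfrak a$.*

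*(b) If $\|A\|_{C^2}\lesssim\mathfrak a$, then $[\![A_y+\varepsilon\lambda pA]\!]\lesssim\varepsilon^{-2}\mathfrak a$.*

*(c) Let $G$ be a local polynomial. Suppose that the field $G$ has $C^3$ norm $\lesssim\mathfrak a$ and that the kernel $DG[\theta_y\Sigma_z]$ has size $\lesssim\mathfrak a$. Then $[\![\mathcal LG]\!]\lesssim\varepsilon^{-1}\mathfrak a$. Both conditions hold with $\mathfrak a=\|G\|$.*

*Proof.* (a) The time integral is $\lesssim\varepsilon^{-4}\mathfrak a$, and its gradient is $\lesssim\varepsilon^{-2}\mathfrak a$. Use (5.1).

(b) We have $Z(A_y+\varepsilon\lambda pA)=\partial_y(ZA)$ and $\|\partial_y^jP_r\varphi\|_\infty\le C\langle r\rangle^{-j/2}\|\varphi\|_{C^j}$. So the time integral is $\lesssim\varepsilon^{-2}\mathfrak a$, and its gradient is $\lesssim\mathfrak a$. Use (5.1).

(c) Let $X=ZG$. By (4.1),
$$\int_0^tP_{t-r}(Z\mathcal LG)\,dr=X(t)-P_tX(0)+\int_0^tP_{t-r}X_{yy}\,dr-\mathcal M(t),$$
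where the kernel of $\mathcal M$ has size $\lesssim\mathfrak a$. The first three terms on the right are $\lesssim\mathfrak a$ in $C^1$. Lemma 5.1 bounds the last. The final assertion follows from (3.1) and (3.6), which give
$$|\partial_y^jDG[\theta_y\Sigma_z]|\lesssim\|G\|\,\langle(x',y'-y)\rangle^{-4},$$
with $y'-y$ measured on the circle. ∎

### 5.1 Terms of order $\varepsilon^4$

With an auxiliary white noise $\xi'$ on $\mathbb R_+\times\mathbb R^2$, define the Gaussian fields
$$\zeta_s=\int_0^s\int S_r\Sigma_z^0\,\xi'(dr,dz),\qquad\zeta=\zeta_\infty.$$
At each point, the $p$-component $P_r\partial_ym_z^0$ of $S_r\Sigma_z^0$ has squared $L^2(dz)$ norm $O(\langle r\rangle^{-3/2})$. For the $v$-component this norm decays exponentially, by Lemma 2.2. The same bounds hold for all derivatives.

Sobolev embedding on unit squares and summation show that $|\zeta|_{k,2}$ has all moments, and that
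$$\big\||\zeta-\zeta_s|_{k,2}\big\|_q\le C\langle s\rangle^{-1/4}.$$
The field $\zeta$ is stationary in $y$. For a local polynomial $H$ put $\overline H=\mathbb EH(\zeta)$.

**Lemma 5.3.** *There is $\kappa_1\in(0,1)$, depending only on the degree of $H$, such that*
$$[\![\varepsilon^4(H-\overline H)]\!]\lesssim\varepsilon^{\kappa_1}\|H\|.$$

*Proof.* Let $\Pi_sH(\eta)=\mathbb EH(S_s\eta+\zeta_s)$, where the expectation is over $\zeta_s$ only. This is a local polynomial with $\|\Pi_sH\|\le C\langle s\rangle^{2\deg H}\|H\|$. Itô's formula for the martingale $\zeta_s$ gives $\partial_s\Pi_sH=\mathcal L_0\Pi_sH$. Hence, with $G=\int_0^s\Pi_rH\,dr$,
$$H-\overline H=(\Pi_sH-\overline H)-\mathcal LG+(\mathcal L-\mathcal L_0)G.$$

By (3.1) and Lemma 2.2, $\|S_s\eta(t)\|_{C^k}\lesssim\langle s\rangle^{-1/4}$. Together with the bound on $\zeta-\zeta_s$, multilinearity gives
$$|\Pi_sH-\overline H|\lesssim\langle s\rangle^{-1/4}\|H\|.$$
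Lemmas 5.2 and 4.1(c) now give, for $s\ge1$,
$$[\![\varepsilon^4(H-\overline H)]\!]\lesssim\big(s^{-1/4}+\varepsilon s^{1+2\deg H}\big)\|H\|.$$
Take $s$ to be a small power of $1/\varepsilon$. ∎

### 5.2 The cubic term

**Lemma 5.4.** *There are a constant $c_K$ and an absolute constant $\kappa_2>0$ such that*
$$[\![\varepsilon^3K(p,p,p)-\varepsilon^4c_K]\!]\lesssim\varepsilon^{\kappa_2}.$$

*Proof.* Put
$$p_s=P_sp,\qquad K_s=K(p_s,p_s,p_s),\qquad\nu_z=P_s\partial_ym_z.$$
Along the solution we use these only for $s\le1/\varepsilon$.

*Step 1: basic bounds.* By Lemma 4.3(b) and (3.1),
$$|K_s|\lesssim\langle s\rangle^{-3/4}\langle s\rangle^{-1/4}\langle s\rangle^{-1/4}=\langle s\rangle^{-5/4}.$$
If $\varphi$ is supported in $|y-y'|\le r_0$, then
$$|P_s\varphi'|_{k,2}\le C\|\varphi\|_{C^{k+1}}\langle s\rangle^{-1}\big\langle y'/\sqrt{\langle s\rangle}\big\rangle^{-2}.$$
By (3.6) it follows that, for the planar formulas,
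$$|\nu_z|_{k,2}+|\nu_z^0|_{k,2}+\varepsilon^{-1}|\nu_z-\nu_z^0|_{k,2}\lesssim e^{-\mu|x'|}\langle s\rangle^{-1}\big\langle y'/\sqrt{\langle s\rangle}\big\rangle^{-2}.\tag{5.3}$$
The right side has $z$-integral $O(\langle s\rangle^{-1/2})$, and its square has $z$-integral $O(\langle s\rangle^{-3/2})$.

The cylinder modifications contribute $\lesssim\varepsilon^{-1}\langle s\rangle\ell^{-2}\lesssim\varepsilon^{10}$ to the quantities estimated below. This is smaller than all the bounds claimed, so we omit these contributions.

By (3.1) and (5.3), $K_s$ satisfies the conditions of Lemma 5.2(c) with $\mathfrak a=1$. Thus $[\![\mathcal LK_s]\!]\lesssim\varepsilon^{-1}$, uniformly in $s$.

*Step 2: an identity.* We have
$$\mathcal L_0K_s=\partial_sK_s+J_s(p_s),\qquad J_s(\varphi)=3\int K(\varphi,\nu_z^0,\nu_z^0)\,dz.$$
The form $J_s$ is reflection invariant, because $\mathcal R\nu^0_{(x',y')}=\nu^0_{(x',-y')}$. Also $\|J_s\|_N\le C_N\langle s\rangle^{-3/2}$.

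By Lemma 4.3(a), $J_s(p_s)=\partial_yA_s$, where $A_s=\tilde J_s(p_s)$ and $\|A_s\|_{C^2}\lesssim\langle s\rangle^{-3/2}$. Define
$$R_s=\varepsilon^{-1}(\mathcal L-\mathcal L_0)K_s-\lambda pA_s.$$
Integrating in $s$ gives
$$K(p,p,p)=K_{1/\varepsilon}-\int_0^{1/\varepsilon}\mathcal LK_s\,ds+\int_0^{1/\varepsilon}(\partial_y+\varepsilon\lambda p)A_s\,ds+\varepsilon\int_0^{1/\varepsilon}R_s\,ds.$$
Multiply by $\varepsilon^3$. By Lemma 5.2, the seminorms of the first three terms on the right are $\lesssim\varepsilon^{1/4}$, $\lesssim\varepsilon$ and $\lesssim\varepsilon$ respectively. It remains to treat the last term.

*Step 3: $R_s$ is integrable.* By (4.2),
$$\begin{aligned}R_s={}&3K(p_s,p_s,P_sb_y)+\beta K_s+3\lambda\int m_z(0)K(p_s,p_s,\nu_z)\,dz\\&+3\int K\big(p_s,\varepsilon^{-1}(\nu_z-\nu_z^0),\nu_z+\nu_z^0\big)dz-\lambda pA_s.\end{aligned}$$
Since $\|\partial_y^jP_sb\|_{C^k}\lesssim\langle s\rangle^{-j/2}$, Lemma 4.3(b) shows that the first term is $\lesssim\langle s\rangle^{-3/2}$. The second is $\lesssim\langle s\rangle^{-5/4}$. The other three are $\lesssim\langle s\rangle^{-3/2}$, by (3.1), (3.6) and (5.3). Hence
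$$|R_s|\lesssim\langle s\rangle^{-5/4}.$$

Let $R_s^0=\mathcal L_1K_s-\lambda pA_s$. This local polynomial does not depend on $\varepsilon$. By Lemmas 2.2 and 4.1, there is an absolute constant $C_1$ with
$$\|R_s^0\|\le C\langle s\rangle^{C_1},\qquad|R_s-R_s^0|\lesssim\varepsilon\langle s\rangle^{C_1}.$$

The polynomial $R_s^0$ is given by the same five terms, with each factor replaced by its leading coefficient in $\varepsilon$. At $\eta=\zeta$, the bounds just used hold for all $s\ge0$ as bounds on every moment of the norms $|\cdot|_{k,2}$, with no loss in $\varepsilon$. This follows from three facts.

- The field $\partial_y^jP_s\zeta^p$, where $\zeta^p$ is the $p$-component of $\zeta$, is Gaussian with variance at most $C\int_s^\infty\langle r\rangle^{-3/2-j}dr$.
- The fields $b^0(\zeta)$, $\beta^0(\zeta)$ and their derivatives are stationary and have all moments.
- The coefficient of $\varepsilon$ in $m_z$ is supported in $|y-y'|\le r_0$, and its $C^{k+1}$ norm has moments $O(e^{-\mu|x'|})$.

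Hölder's inequality therefore gives $|\overline{R_s^0}|\le C\langle s\rangle^{-5/4}$. Define
$$c_K=\int_0^\infty\overline{R_s^0}\,ds.$$

*Step 4: averaging.* Fix $1\le s_0\le1/\varepsilon$. For $s\le s_0$, replace $R_s$ by $R_s^0$ and use Lemma 5.3. For $s\ge s_0$, use the decay of $R_s$ and $\overline{R_s^0}$ together with Lemma 5.2(a). This gives
$$\Big[\!\!\Big[\varepsilon^4\Big(\int_0^{1/\varepsilon}R_s\,ds-c_K\Big)\Big]\!\!\Big]\lesssim s_0^{C_1+1}\varepsilon^{\kappa_1}+s_0^{-1/4}.$$
Take $s_0$ to be a small power of $1/\varepsilon$. ∎

We can now define
$$c_4=\overline{H_2-\lambda p\tilde J(p)}+c_K.\tag{5.4}$$
The right side involves only $F_0,F_1,F_2$ and $\mathcal L_0,\mathcal L_1,\mathcal L_2$, so the definition is not circular.

**Proposition 5.5.** *There is an absolute constant $\kappa_0\in(0,1)$ such that*
$$[\![\varepsilon^2(F-c_2-\varepsilon^2c_4)]\!]\lesssim\varepsilon^{\kappa_0}.$$

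*Proof.* Multiply (4.4) by $\varepsilon^2$. By Lemma 5.2(c) and (a), the generator term and the remainder each contribute $\lesssim\varepsilon$. By Lemma 4.3(a),
$$\varepsilon^3J(p)=\varepsilon^3(\partial_y+\varepsilon\lambda p)\tilde J(p)-\varepsilon^4\lambda p\tilde J(p).$$
The first term on the right contributes $\lesssim\varepsilon$, by Lemma 5.2(b). Apply Lemma 5.3 to $H_2-\lambda p\tilde J(p)$, and Lemma 5.4 to $K$. ∎

## 6. Proof of Theorem 1

The exponent $\kappa_0$ and the finitely many exponents $C'$ are absolute. Fix $\delta$ so small that $\delta<\kappa_0/4$ and $C'\delta<\kappa_0/4$ for all of them.

### Step 1: comparison with the stochastic heat equation

Define a white noise on the circle by
$$\xi^*(dt,dy')=\sigma^{-1}\int\alpha(x')\,\tilde\xi(dt,dx',dy').$$
Let $Y^*$ be the solution in Lemma 2.4 driven by this noise. The mild form of (3.5) is
$$Y(t)=P_tY(0)+\varepsilon^2\int_0^tP_{t-r}\big[Z(F-c_2-\varepsilon^2c_4)\big]dr+\varepsilon\int_0^t\!\!\int P_{t-r}(Zm_z)\,\tilde\xi(dr,dz).\tag{6.1}$$
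Since $\int m_z^0(\bar y)\,d\bar y=\alpha(x')$,
$$\begin{aligned}P_{t-r}(Zm_z)(y)={}&\Gamma_{t-r}(y-y')Z(y')\alpha(x')+P_{t-r}\big(Zm_z-Z(y')m_z^0\big)(y)\\&+Z(y')\int\big(\Gamma_{t-r}(y-\bar y)-\Gamma_{t-r}(y-y')\big)m_z^0(\bar y)\,d\bar y.\end{aligned}$$

The kernel $Zm_z-Z(y')m_z^0$ has size $\lesssim\varepsilon$, by (3.6) and $Z_y=\varepsilon\lambda pZ$. By Lemma 5.1, its contribution to (6.1) is $\lesssim\varepsilon$ in every moment of the supremum norm.

In the last term, $m_z^0(\bar y)$ depends only on $x'$ and $\bar y-y'$, and vanishes for $|\bar y-y'|>r_0$. By Minkowski's inequality and (5.2), its contribution to (6.1) has quadratic variation $\lesssim\varepsilon^2$. By Lemma 2.1, this contribution is also $\lesssim\varepsilon$.

With Proposition 5.5, it follows that $D=Y-Y^*$ satisfies, for $t\le\tau$,
$$D(t,y)=\mathcal E(t,y)+\varepsilon\sigma\lambda\int_0^t\!\!\int\Gamma_{t-r}(y-y')D(r,y')1_{r\le\tau}\,\xi^*(dr,dy'),$$
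where $\|\sup_{t\le\tau,\,y}|\mathcal E|\|_q\lesssim\varepsilon^{\kappa_0}$. Let $e(t)=\sup_y\|D(t,y)1_{t\le\tau}\|_q$. BDG gives
$$e(t)^2\le C\|\sup|\mathcal E|\|_q^2+C\varepsilon^2\int_0^t(t-r)^{-1/2}e(r)^2dr.$$
Since $\varepsilon^2\sqrt{T_\varepsilon}=\sqrt T$, Gronwall's lemma gives $e(t)\lesssim\varepsilon^{\kappa_0}$. Apply Lemma 2.1 to the stochastic integral, and then Markov's inequality. We obtain $\sup_{t\le\tau}\|D\|_\infty\le\varepsilon^{2\kappa_0/3}$ w.o.p.

The inverse of $e_\lambda$ on $[-\Lambda-1,\Lambda+1]$ has Lipschitz constant $\varepsilon^{-o(1)}$. By Lemma 2.4, w.o.p.
$$\sup_{t\le\tau}\|h-h^*\|_\infty\le\varepsilon^{\kappa_0/2}.\tag{6.2}$$

### Step 2: w.o.p. $\tau=T_\varepsilon$

We show that w.o.p. none of (i)–(iv) holds at time $\tau$.

*Condition (iv).* This is excluded by (6.2) and $|h^*|\le\Lambda$.

*Condition (iii).* We bound the seminorm $[\,\cdot\,]$ of the three terms of (6.1). For the first it is $O(\varepsilon)$, by (5.1). For the second it is at most $\varepsilon$ w.o.p., by Proposition 5.5. By (3.6), the kernel $\varepsilon Zm_z$ has size $\varepsilon^{1-o(1)}$, with no loss in $\delta$. So Lemma 5.1 bounds the third by $\varepsilon^{1-\delta/2}$ w.o.p. Hence
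$$[h]\le\|Z^{-1}\|_\infty[Y]<\varepsilon^{1-\delta}.$$

*Condition (ii).* There is no noise in $|x|>\ell+r_0$. There, the bounded function $\omega=|u-\Phi(x-ct)|^2$ satisfies $(\partial_t-\Delta)\omega\le C\omega$. The maximum principle gives $\omega\le Ce^{Ct-\mu(|x|-\ell)}$. Thus $|v|\le1$ for $|x|\ge3\ell$.

For $|x|\le3\ell$, use the mild form of the $v$-component of (3.4), with $v(0)=0$. By Lemma 2.2, the drift contributes $\lesssim\varepsilon$. By (3.6), $n_z+m_zU_x$ is bounded by a constant as an $L^2(dz)$-valued function of $w$, and so are its first two derivatives. By Lemma 2.2 and BDG, the stochastic convolution has bounded pointwise moments. Lemma 2.1 gives $\|v\|_\infty\le\varepsilon^{-\delta/2}$ w.o.p.

*Condition (i).* For integers $0\le j\le T_\varepsilon$ and $t\in[j,j+2]$, let
$$X_j(t)=\varepsilon\int_j^te^{(t-r)\Delta}\big(1_{r\le\tau}\,g(u)\,dW\big),$$
with the truncated noise. By BDG, its derivatives up to order $k_1$ have pointwise moments at most $C(q,C_*)\varepsilon$. These moments have Gaussian decay in $|x|-\ell$ beyond the support of the noise. Summing over unit cubes as in Lemma 2.1, we find that w.o.p. $\|X_j(t)\|_{C^{k_1}}\le1$ for all $j$ and $t$.

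Up to $\tau$ we have
$$|u|\le\|\Phi\|_\infty+1,\qquad(\partial_t-\Delta)(u-X_j)=f(u).$$
A $C^k$ bound on $u$ therefore gives a $C^{k+1}$ bound on $u-X_j$ at slightly later times. After $k_1$ such steps we get $\|u(t)\|_{C^{k_1}}\le C_{**}$ for $t\in[j+1,j+2]$ with $t\le\tau$. For $t\le1$ the same bound follows from the smoothness of $u(0)$. The constant $C_{**}$ does not depend on $C_*$. Choosing $C_*=C_{**}+1$ excludes (i).

### Step 3: conclusion

By Step 2 and (6.2), w.o.p.
$$\big|u^\ell(t,x,y)-\Phi(x-c_\varepsilon t-h^*(t,y))\big|\le\varepsilon^{1-\delta}+C\varepsilon^{\kappa_0/2}$$
for all $t\le T_\varepsilon$ and all $(x,y)$.

Extend $\xi^*$ from $|y'|<\ell/2$ to the whole line by using $\sigma^{-1}\int\alpha(x')\,\xi(dt,dx',dy')$ outside that interval. This part of $\xi$ was not used in the truncated system, so the extension is a space-time white noise. Let $\Xi^\varepsilon$ be its rescaling to the variables $(\varepsilon^4t,\varepsilon^2y)$, and let $\mathcal H^\varepsilon$ be the corresponding solution of (1.2).

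Then $e_\lambda(\mathcal H^\varepsilon(\varepsilon^4t,\varepsilon^2y))$ solves (2.1) on the line. By Lemmas 2.3(b) and 2.4, w.o.p.
$$|h^*(t,y)-\mathcal H^\varepsilon(\varepsilon^4t,\varepsilon^2y)|\le\varepsilon^{1/2}\qquad(t\le T_\varepsilon,\ |y|\le\ell/8).$$
Finally, Lemma 2.3(a) replaces $u^\ell$ by the solution on the plane. Since $\varepsilon^{-M}=\varepsilon\ell$, Theorem 1 follows with $\kappa=\kappa_0/3$. ∎
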